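# The exact spin-glass boundary of the four-state fermionic Ising model in a transverse field

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the infinite-range Ising spin glass in a transverse field $\Gamma$ with spins written as fermion bilinears, using neither the static approximation nor a replica Ansatz. An on-site repulsion $U$ joins the four-state (4S) model, $U=0$, to the two-state (2S) model, $U=\infty$. For every $U\ge0$ and every positive temperature we prove that there is a single critical coupling $J_c$, given by a one-site equation. The transition is continuous, and replica symmetry is broken for all $J>J_c$. The two representations have different boundaries, with $1<J_c^{4S}/J_c^{2S}\le1+1/\cosh\beta\Gamma$. Both models are paramagnetic at all temperatures when $\Gamma\ge1.71J$, which excludes the static value $\Gamma_c=2J$.

## 1 Introduction

A transverse field is the simplest way to give quantum dynamics to the Sherrington–Kirkpatrick spin glass. At zero field the ordered phase breaks replica symmetry [1]. One would like to know where this phase ends when the spins can tunnel, and whether the symmetry stays broken up to that point.

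Bray and Moore [2] reduced the paramagnetic phase to a self-consistent problem for one spin in imaginary time. For ordinary spins, perturbative and numerical work places the quantum critical point near $\Gamma=1.5J$ [3] and indicates that replica symmetry is unstable throughout the ordered phase [4]. The rigorous literature contains the high-temperature solution [5], replica symmetry breaking at small fields [6], and variational formulas for the free energy [7]. Manai and Warzel recently found the boundary of a modified, self-overlap-corrected model [8]. For the unmodified model they proved that the overlap vanishes when $\Gamma>4J\tanh\beta\Gamma$ [9].

In the fermionic representation each site has two further states, empty and doubly occupied, which we call vacancies. They are kept in the 4S model and removed in the 2S model [10]. Santos and Theumann [11] treated both models with one step of replica symmetry breaking in the static approximation, which later work retained [12]. They found similar critical lines, a common endpoint $\Gamma_c=2J$ in our units, and an unstable replica-symmetric solution in the whole ordered phase.

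Here we determine the boundary exactly in the presence of vacancies. Vacancies can make a spin-glass transition discontinuous [12]. They also destroy the GHS and Lebowitz inequalities, and the Ding–Song–Sun inequality [13] used in [9]. We replace these by a sharpened Simon inequality, whose gain outweighs the effect of the vacancies at every temperature. Section 2 contains the model, the theorem and its proof, and Section 3 the discussion.

## 2 The model and results

Let $\sigma_i=n_{i\uparrow}-n_{i\downarrow}$ and $\sigma_i^x=a^\dagger_{i\uparrow}a_{i\downarrow}+a^\dagger_{i\downarrow}a_{i\uparrow}$. With independent standard Gaussian variables $g_{il}$,

$$
H=-\frac J{\sqrt N}\sum_{i<l}g_{il}\sigma_i\sigma_l-\Gamma\sum_i\sigma_i^x+\frac U2\sum_i(n_{i\uparrow}+n_{i\downarrow}-1)^2 .
$$

Our $J$ is $\sqrt2$ times that of [11]. Put

$$
j=\beta J,\qquad b=\beta\Gamma,\qquad W=2e^{-\beta U/2}\in[0,2],\qquad f_N=N^{-1}\mathbb E\log\operatorname{Tr}e^{-\beta H}.
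$$

Imaginary time runs over a circle of length one. A kernel is a continuous even function on this circle, $*$ is convolution, and $(f,g)=\int fg$.

In the path integral each site carries the measure $\pi+W\delta_0$. Here $\pi$ gives weight $b^n$ to periodic $\pm1$ paths with $n$ jumps, and $\delta_0$ is the vacancy path $\sigma\equiv0$. With $S=\int\sigma$, define

$$
Z(K,h)=\int\pi(d\sigma)\exp\Big\{\tfrac12\iint K(t-s)\sigma(t)\sigma(s)+hS\Big\}.
$$

Let $m$ and $c(\tau)$ be the magnetization and truncated correlation of this 2S measure. With vacancies included, the truncated correlation is

$$
D_{K,h}=p\,c+p(1-p)m^2,\qquad p=\frac Z{Z+W}. \tag{1}
$$

Write $\mathcal T(K)=D_{K,0}$. The Bray–Moore equation is

$$
C=\mathcal T(j^2C),\qquad C\ge0. \tag{2}
$$

A solution with $j\int C=1$ is called *critical*.

For $K=h=0$ we have $Z=2\kappa$, where $\kappa=\cosh b$, and

$$
c_0(\tau)=\frac{\cosh b(1-2|\tau|)}{\kappa}\ge\frac1\kappa,\qquad
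\chi_0=\int c_0=\frac{\tanh b}b,\qquad
\int c_0^2=\frac{\chi_0+\kappa^{-2}}2 .
$$

For the free 4S site, the fourth cumulant at times $0,0,\frac12,\frac12$ is $p^2(\kappa^{-1}-2\kappa^{-2})$. It is positive when $\kappa>2$, so the inequalities mentioned above do fail.

For $K,h\ge0$ the 2S measure is a Trotter limit of finite Ising ferromagnets. By Griffiths' inequalities, $Z$, $m$ and $c+m^2$ increase with $K$ and $h$. Hence $\mathcal T$ is increasing. Moreover $\mathcal T(K)$ is $2b$-Lipschitz in time, since $|c(t)-c(s)|\le1-c_0(t-s)$ at $h=0$.

For replicas $\alpha,\alpha'$ let $R_{\alpha\alpha'}(t,s)=N^{-1}\sum_i\sigma_i^\alpha(t)\sigma_i^{\alpha'}(s)$. The overlap is $R=R_{12}(0,0)$. As usual, we define its limiting law through a small generic perturbation. We add to the exponent of the path integral

$$
\lambda N\|R_{11}\|_2^2+\frac N2\iint V(t-s)R_{11}(t,s)+\sum_{r\ge3}e_r\int H_r(\sigma(t))\,dt. \tag{3}
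$$

The $H_r$ are independent Gaussian $r$-spin Hamiltonians with covariance $NR^r$. The kernel is $V=\sum_nv_nV_n$, where $V_n$ has Fourier coefficients $(\omega^2+\Omega_n^2)^{-1}$ and $\Omega_n$ enumerates the rationals in $[1,2]$. The parameters $\theta=(\lambda,v_n,e_r)$ are independent and uniform in $[0,\varepsilon]$, $[0,\varepsilon2^{-n}]$ and $[0,\varepsilon2^{-r}]$.

Lemma 5 shows that, for small $\varepsilon$ and almost every $\theta$, the law of $R$ converges as $N\to\infty$ to a measure $\mu_\theta$. A *Parisi measure* at $j$ is any limit of such measures as $\theta\to0$ and the coupling tends to $j$.

**Theorem.** *Fix $0<\beta<\infty$, $\Gamma\ge0$ and $0\le U\le\infty$.*

*(a) Equation (2) has a critical solution $C_*$ for exactly one coupling $j_c=\beta J_c$. It has exactly one solution with $j\int C\le1$ if $j\le j_c$, and none if $j>j_c$.*

*(b) For $j\le j_c$ the only Parisi measure is $\delta_0$. In the unperturbed model, with $C$ as in (a),*

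$$
f_N\to\log\big(W+Z(j^2C,0)\big)-\frac{j^2}4\int C^2,\qquad \mathbb E\langle R^2\rangle\to0 .
$$

*(c) For $j>j_c$ the support of every Parisi measure contains both $0$ and a positive point. In particular, the variance of $\mu_\theta$ stays bounded away from zero as $\theta\to0$.*

*(d) The Parisi measures converge to $\delta_0$ as $j\downarrow j_c$. The limit $f$ of the unperturbed $f_N$ exists for all $j$ and is not analytic at $j_c$.*

*(e) For $U<\infty$, with $p_*=C_*(0)$,*

$$
1<p_*^{-1/2}<\frac{J_c(U)}{J_c(\infty)}\le\frac1{p_*}\le1+\frac{e^{-\beta U/2}}{\cosh\beta\Gamma}.
$$

*For all $U$, we have $(2-\sqrt2)\,\Gamma\coth\beta\Gamma\le J_c\le\Gamma\coth(\beta\Gamma/2)$.*

We first derive the one-site inequalities and then the exact saddle point equations.

### Inequalities for ferromagnets

Consider a finite zero-field Ising ferromagnet. Put

$$
a(t,s)=\langle\sigma_t\sigma_s\rangle,\qquad G_s(t,u)=a(t,u)-a(t,s)a(s,u)\ge0 .
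$$

**Lemma 1.** *For every even set $B$ of sites,*

$$
\langle\sigma_t\sigma_s\sigma_B\rangle\le a(t,s)\langle\sigma_B\rangle+\sum_{u\in B}G_s(t,u)\langle\sigma_s\sigma_u\sigma_B\rangle. \tag{4}
$$

*If $\partial$ is the derivative in any one coupling, then*

$$
\partial G_s(t,u)\ge-2a(s,u)\,\partial a(t,s). \tag{5}
$$

With $a$ in place of $G_s$, (4) is Newman's Gaussian inequality [14]. For $|B|=2$ it is a form of GHS.

*Proof.* We use random currents [15]. Let $[A,A';E]$ be the normalized weight of pairs of currents with sources $A,A'$ whose sum lies in $E$. Without $E$ this weight is $\langle\sigma_A\rangle\langle\sigma_{A'}\rangle$. Juxtaposition of sets denotes symmetric difference. The switching lemma says that on the event $x\leftrightarrow y$ both source sets may be changed by $xy$.

Take sources $Bts$ and $\emptyset$. If $t\not\leftrightarrow s$, the cluster of $t$ meets $B$ by parity. Hence

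$$
1_{t\not\leftrightarrow s}\le\sum_{u\in B}\big(1_{t\leftrightarrow u}-1_{t\leftrightarrow s\leftrightarrow u}\big).
$$

The left side has weight $\langle\sigma_t\sigma_s\sigma_B\rangle-a(t,s)\langle\sigma_B\rangle$. The event $t\leftrightarrow u$ has weight $a(t,u)\langle\sigma_s\sigma_u\sigma_B\rangle$. The last event has weight $[B,ts;u\leftrightarrow s]$.

Condition on the cluster of $u$. If it misses $s$, both sources of the second current lie outside it, so Griffiths' inequality gives

$$
[B,ts;u\not\leftrightarrow s]\le a(t,s)[B,\emptyset;u\not\leftrightarrow s].
$$

Passing to complements,

$$
[B,ts;u\leftrightarrow s]\ge a(t,s)[B,\emptyset;u\leftrightarrow s]=a(t,s)a(s,u)\langle\sigma_s\sigma_u\sigma_B\rangle .
$$

This proves (4). For the coupling on the edge $xy$, switching gives

$$
\begin{aligned}
a(t,s)\partial a(s,u)-a(s,u)\partial a(t,s)
&=[tuxy,\emptyset;t\leftrightarrow s]-[tuxy,\emptyset;u\leftrightarrow s]\\
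&\le[tuxy,\emptyset;t\not\leftrightarrow u]=\partial a(t,u),
\end{aligned}
$$

which is (5). ∎

**Lemma 2.** *Let $c_*$ be the correlation of a zero-field ferromagnet with couplings $I^*$. Let $m,c$ be the magnetization and truncated correlation of a ferromagnet in a field $h\ge0$, with couplings $I\le I^*+k$ and $k\ge0$. Fix $s$ and put $\varphi(u)=\sum_vk_{uv}c(v,s)$. If $0\le\eta(u)\le c_*(s,u)$ and $\sum_{u,v}\eta(u)k_{uv}\le\frac12$, then*

$$
c(t,s)\le(1-m_s^2)\,c_*(t,s)+\sum_u\big[c_*(t,u)-c_*(t,s)\eta(u)\big]\varphi(u). \tag{6}
$$

*If $h=0$ and $I\ge I^*$, the condition on $\sum\eta k$ is not needed.*

*Proof.* First let $h=0$. Let $a$ and $G$ refer to the couplings $I^0=\min(I,I^*)$. Expand the Boltzmann factor of $I-I^0$ and apply (4) to each monomial. Repeated sites only add nonnegative terms. Resumming gives

$$
c(t,s)\le a(t,s)+\sum_uG_s(t,u)\varphi(u).
$$

If $I^0=I^*$, this implies (6).

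Otherwise split $\varphi=w\varphi+(1-w)\varphi$, with $w(u)=\eta(u)/c_*(s,u)$ and $0/0=0$. In the second part use $G_s\le c_*$. In the first, raise the couplings from $I^0$ to $I^*$ with $\varphi$ held fixed. By (5),

$$
\partial\Big[a(t,s)+\sum_uG_s(t,u)w(u)\varphi(u)\Big]\ge\partial a(t,s)\Big[1-2\sum_u\eta(u)\varphi(u)\Big]\ge0 .
$$

The value at $I^*$ gives (6).

For $h>0$, represent the field by a ghost site $g$. Switching gives $c(t,s)=[ts,\emptyset;s\not\leftrightarrow g]$. Conditioning on the cluster of $g$, as in [15], gives $c=\mathbb E\,c_A$. Here $A$ is the complement of that cluster for two sourceless currents, and $c_A$ is the zero-field correlation in $A$, extended by zero. Taking $t=s$ shows that $\mathbb P(s\in A)=1-m_s^2$. Apply the zero-field result for each $A\ni s$ and average. ∎

### One fermionic site

Fix a reference kernel $K_*\ge0$. Let $Z_*$, $c_*$, $p_*=1-\nu$ and $C_*=p_*c_*$ be its zero-field quantities, and put $\chi_*=\int C_*$. For $K\ge0$ put $k=(K-K_*)_+$ and $\delta=\int k$.

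**Lemma 3.** *Suppose that either*

*(i) $h=0$ and $K\ge K_*$, or*

*(ii) $K_*=j_*^2C_*$ for a critical solution at coupling $j_*$, and $\delta\le j_*-1$.*

*Then, with $\varepsilon_*>0$ independent of $K$ and $h$,*

$$
\int(D_{K,h}-C_*)_+\le(1-\varepsilon_*)\,\chi_*\,\delta\int D_{K,h}. \tag{7}
$$

*Proof.* By symmetry take $h\ge0$. Both $\nu$ and $1-p$ are at most $1/(1+\kappa)$.

*Step 1. In case (ii),*

$$
4\nu(j_*-1)<1,\qquad \nu\Big(\kappa+j_*-1+\frac1{2\chi_0}\Big)\le1. \tag{8}
$$

We may assume $\nu>0$. Write $j=j_*\ge1$, $r=1/\chi_0$, $y=\kappa\chi_0$ and $\ell=j/2r$. The bounds $y\ge1+b^2/6$ and $r\le1+\min(b,b^2/3)$ give $y\ge(1+r)/2$ and $y\ge r-2$.

The kernels $K_*$ and $c_0$ are positive definite, and $\int K_*=j$. Jensen's inequality therefore gives $Z_*\ge2\kappa e^{(K_*,c_0)/2}\ge2\kappa e^\ell$. Thus

$$
1/\nu\ge1+\kappa e^\ell,\qquad j=1/\chi_*\le r/p_*\le r+e^{-\ell}.
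$$

If $j>r$ then $\ell>\frac12$. So in every case $j<r+\frac23$.

From $e^\ell\ge\sqrt e\,(\ell+\frac12)$ we obtain

$$
\kappa e^\ell\ge0.82\,y(j+r)\ge0.82\,(j^2-\tfrac19).
$$

The quadratic $0.82(j^2-\frac19)-4j+5$ has negative discriminant. This proves the first inequality in (8).

Since $\kappa e^\ell\ge\kappa+jy/2$, the second follows if $2+j(y/2-1)-r/2\ge0$. For $r\le3$, use $y\ge(1+r)/2$ and $j\le r+1$, which give the lower bound $(r^2-4r+5)/4>0$. For $r\ge3$, use $y\ge2$ and $j\ge1$, which give the lower bound $(y+2-r)/2\ge0$.

*Step 2. Choice of $\eta$.* Since $\chi_0\ge1/\kappa$,

$$
(1+\kappa)\int c_0^2-\chi_0=\tfrac12\big[(\kappa-1)\chi_0+(1+\kappa)\kappa^{-2}\big]>\tfrac12 .
$$

Hence some $\alpha\in[0,1)$ makes $\zeta=\alpha(c_0-\nu)$ satisfy $(\zeta,c_0)=\nu/2$. The inequalities $\int c_0^2\ge\chi_0^2$ and $\int c_0^2\ge\chi_0/2$ give

$$
(\zeta,c_0)\ge\frac{\int c_0^2}{\chi_0}\int\zeta\ge\frac12\int\zeta,
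$$

so $\int\zeta\le\nu$.

Take $\eta=\nu+\zeta+\varepsilon_*$. For small $\varepsilon_*$ we have $\eta<c_0\le c_*$. In case (ii) we also have $\delta\int\eta<\frac12$, by (8). Lemma 2 passes to the Trotter limit and gives

$$
c\le(1-m^2)c_*+\Delta,\qquad \Delta=c_**\varphi-(\eta,\varphi)c_*,\qquad\varphi=k*c .
$$

Here $\Delta\ge0$, because $c_*(t-u)\ge c_*(t)c_*(u)$.

Put $\rho=Z_*/Z(K,h)$, so that $p-p_*=p\nu(1-\rho)$. Using (1) and $\kappa c_*\ge1$,

$$
D_{K,h}-C_*\le p\Delta+p\,c_*X,\qquad X=\nu(1-\rho)-m^2+(1-p)\kappa m^2. \tag{9}
$$

*Step 3. We show that $X\le(\zeta,\varphi)$.* If $\rho\ge1$ then $X\le0$, so assume $\rho<1$. Let $K_1=\min(K,K_*)$ and $\Phi=k*(c+m^2)=\varphi+\delta m^2$. Convexity of $\log Z$ in the kernel gives

$$
1-Z(K_1,h)/Z(K,h)\le\Phi(0)/2 .
$$

For the fixed kernel $K_1$, the product $Z^2\,\partial_hm$ is an integral of $\frac12(S-S')^2\cosh h(S+S')$ over two paths. It is therefore at least $Z(K_1,0)^2\chi_0$. Multiplying by $2m/Z^2$ and integrating in $h$ gives

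$$
1-\frac{Z(K_1,0)^2}{Z(K_1,h)^2}\le\frac{m(K_1,h)^2}{\chi_0}\le\frac{m^2}{\chi_0}.
$$

The ratio $\rho_1=Z_*/Z(K_1,h)$ is at least $\rho$ and at least $Z(K_1,0)/Z(K_1,h)$. Consequently

$$
1-\rho\le\frac{\Phi(0)}2+(1-\rho_1)_+\le\frac{\Phi(0)}2+\frac{m^2}{\chi_0(1+\rho)}.
$$

Griffiths' inequality gives $\Phi(u)\ge\Phi(0)c_0(u)$, and so $(\zeta,\varphi)\ge\nu\Phi(0)/2-\nu\delta m^2$. Since $1-p=\nu-p\nu(1-\rho)$,

$$
\begin{aligned}
X-(\zeta,\varphi)&\le m^2\Big\{\nu\Big[\frac1{\chi_0(1+\rho)}+\delta+\kappa-\kappa p(1-\rho)\Big]-1\Big\}\\
&\le m^2\Big\{\nu\Big[\frac1{2\chi_0}+\delta+\kappa\Big]-1\Big\}.
\end{aligned}
$$

The last line uses $\kappa p\ge1/(2\chi_0)$. The result is zero in case (i), and nonpositive in case (ii) by (8).

Finally, integrate (9):

$$
\int(D_{K,h}-C_*)_+\le p\,\frac{\chi_*}{p_*}\,(1-\eta+\zeta,\varphi)=\frac{\chi_*}{p_*}(p_*-\varepsilon_*)\,\delta\int pc .
$$

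Since $pc\le D_{K,h}$, this proves (7). ∎

**Proof of (a).** We have $\int\mathcal T(K)\ge\chi_0/2$. Thus $K\mapsto\mathcal T(K)/(\int\mathcal T(K))^2$ maps a compact convex set of nonnegative, uniformly Lipschitz kernels continuously into itself. Schauder's theorem gives a fixed point, which yields a critical solution.

Iterating (2) from zero gives the minimal solution $C_{\min}(j)$, which increases with $j$. Let $C$ be any solution with $j\int C\le1$. Lemma 3(i) gives

$$
\int(C-C_{\min})\le(1-\varepsilon_*)\,j^2\int C_{\min}\int C\int(C-C_{\min}).
$$

Hence $C=C_{\min}$. Since $j\int C_{\min}(j)$ is strictly increasing, (a) follows. ∎

From now on $C_*$ is the critical solution and $K_*=j_c^2C_*$.

**Lemma 4.** *Let $j\le j_c$ and let $Y$ be a real random variable. If $D\ge0$ satisfies $D=\mathbb E D_{j^2D,Y}$ and $j\int D\le1$, then $D_{j^2D,h}\le C_*$ for every $h$.*

*Proof.* The kernels $D$ and $C_*$ are positive definite, and $D\le1$. Thus

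$$
\delta\le j^2\int(D-C_*)_+\le j^2\int D(1-C_*)\le j^2(1-\chi_*)\int D\le j_c-1 .
$$

Averaging (7) over $h=Y$ gives $\delta\le(1-\varepsilon_*)\,j^2\chi_*\,\delta\int D\le(1-\varepsilon_*)\delta$. Hence $\delta=0$, and (7) gives the claim. ∎

### The saddle point equations

Put $\xi(x)=j^2x^2/2+\sum_re_r^2x^r$ and $\vartheta(x)=x\xi'(x)-\xi(x)$. For small $\varepsilon$, the function $\xi$ is convex on $[-1,1]$. Given a kernel $\Lambda$ and a probability measure $\mu$ on $[0,1]$, let $\Psi(s,h)$ solve

$$
\partial_s\Psi+\tfrac12\xi''(s)\big(\Psi''+\mu([0,s])\Psi'^2\big)=0,\qquad
\Psi(1,h)=\log\big(W+Z(\Lambda+V-\xi'(1),h)\big).
$$

Primes on $\Psi$ are derivatives in $h$. Define

$$
\mathcal F_Q(\Lambda,\mu)=\Psi(0,0)+\tfrac12\int\vartheta\,d\mu-\tfrac12(\Lambda,Q)+\tfrac12\int\xi(Q)+\lambda\int Q^2 .
$$

**Lemma 5.** *The limit $f(\theta)$ of the perturbed $f_N$ exists. For almost every $\theta$:*

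1. *$R_{11}(t,s)$ converges in probability in $L^2$ to $Q(t-s)$, where $Q$ is a deterministic $2b$-Lipschitz kernel.*
2. *The law of $R$ converges to a measure $\mu_\theta$ on $[0,1]$, and $\max\operatorname{supp}\mu_\theta\le\min Q$.*
3. *$f(\theta)=\min_{\Lambda,\mu}\mathcal F_Q(\Lambda,\mu)$, and the minimum is attained at $(\xi'(Q)+4\lambda Q,\ \mu_\theta)$.*

*Proof. Step 1. Observables at one time.* For fixed disorder, the path measure is a mixture of quantum Gibbs states. Indeed, the $\lambda$ term in (3) is a Gaussian average over additional static couplings. The $V$ term comes from oscillators $B_{i,n}$ of frequency $\Omega_n$, coupled through $\sqrt{v_n}\,\sigma_iB_{i,n}$.

Let $A$ be a real function of the configuration at one time. By the spectral theorem, $\langle A(0)A(t)\rangle$ is nonnegative and convex on $[0,1]$. This gives the double-commutator bound (compare [16])

$$
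\langle(A(t)-A(0))^2\rangle\le\lim_{\tau\downarrow0}\tau^{-1}\langle(A(\tau)-A(0))^2\rangle .
$$

Each spin jumps at mean rate $b\langle\sigma^x\rangle\le b$, and different spins do not jump together. Given the spins, $B_{i,n}$ equals $\sqrt{v_n}\,V_n*\sigma_i$ plus independent Gaussian noise of covariance $V_n$.

The right side is therefore $O(1/N)$ for $A=N^{-1}\sum a_i\sigma_i$ with $|a_i|\le1$, and also for $A=N^{-1}\sum\sigma_iB_{i,n}$. The first choice, with $a$ taken from another replica, gives $R_{12}(t,s)-R\to0$. The second shows that $\int V_n(t-s)R_{11}(t,s)\,ds$ is asymptotically independent of $t$.

*Step 2. The self-overlap.* The function $\bar f=\limsup f_N$ is convex and Lipschitz in each parameter. All its partial derivatives therefore exist at almost every $\theta$. Fix such a point and a subsequence along which $f_N(\theta)\to\bar f(\theta)$.

Any limit of $f_N$ along this subsequence is convex, lies below $\bar f$ and touches it at $\theta$. It thus has the same partial derivatives there. By convexity and Gaussian concentration, the intensive observable conjugate to each parameter concentrates at that derivative [18].

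The bound on the jump rate makes $R_{11}$ tight in $L^2$. Let $\mathcal R$ be a limit in law. By Step 1 and concentration, $\int V_n(t-s)\mathcal R(t,s)\,ds$ is a deterministic constant for each $n$. By analyticity in the frequency, the $V_n$ determine even functions. Hence

$$
\mathcal R(t,t+\tau)+\mathcal R(t,t-\tau)=2Q(\tau)
$$

with $Q$ deterministic. Since $\mathcal R$ is symmetric, the $n$-th Fourier coefficient of $t\mapsto\mathcal R(t,t+\tau)$ is annihilated by $1+e^{-2\pi in\tau}$ for $n\ne0$. It vanishes for almost every $\tau$, so $\mathcal R(t,s)=Q(t-s)$. The jump rate also gives the Lipschitz bound.

*Step 3. Existence of the limit and the upper bound.* By Gaussian concentration, restricting to $\|R_{11}-Q\|_2\le\varepsilon'$ changes $f_N$ by $o(1)$ along the subsequence.

Apply the Guerra–Toninelli interpolation [17] to many blocks of one large size, each restricted in this way. The self-overlap terms are $O(\varepsilon')$, and the remaining term has the favourable sign because $\xi$ is convex. Thus $\liminf f_N\ge\bar f-O(\varepsilon')$. The limit exists at almost every $\theta$, hence at all $\theta$ by continuity. Step 2 now holds along the full sequence.

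Next let $\mu$ have finite support with largest point $q'$, and take its Ruelle cascade, with overlaps $q_{\alpha\alpha'}$. In the restricted model use Guerra's interpolation [17] with static fields $\sum_iz_i(\alpha)S_i$, where $z_i$ has covariance $\xi'(q_{\alpha\alpha'})$. The one-replica terms in the derivative are constant up to $O(\varepsilon')$. The two-replica term is the average of

$$
-\tfrac12\iint\big[\xi(R_{12})-R_{12}\,\xi'(q_{\alpha\alpha'})+\vartheta(q_{\alpha\alpha'})\big]\le0 .
$$

At the decoupled end insert the factor $\exp\{\frac N2\iint(\Lambda-\xi'(q'))(R_{11}-Q)\}$, which is $e^{O(\varepsilon'N)}$, and drop the restriction. The cascade recursion is the equation for $\Psi$. Letting $\varepsilon'\to0$ gives $f\le\mathcal F_Q(\Lambda,\mu)$. This extends to all $\mu$ by continuity.

*Step 4. The cavity identity.* Integrate by parts in the concentration of $N^{-1}\int H_r$. The self-overlap term cancels by Step 2, and the other overlaps are static by Step 1. We obtain the Ghirlanda–Guerra identities for $R^r$, $r\ge3$, and hence for all continuous functions of $R$.

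We use the theorems of Talagrand and Panchenko [18]. An exchangeable positive semidefinite overlap array satisfying these identities has nonnegative entries. Its off-diagonal law is determined by the law of one entry, and is a limit of Ruelle cascades. The relations $\partial f/\partial e_r=e_r(\int Q^r-\int s^r d\mu_\theta)$ determine $\mu_\theta$, so the whole array converges.

The Aizenman–Sims–Starr computation [17,18] gives, up to $o(1)$,

$$
\begin{aligned}
(N+1)f_{N+1}-Nf_N={}&\mathbb E\log\Big\langle\int(\pi+W\delta_0)(d\sigma_0)\,
e^{\int z(\sigma(t))\sigma_0(t)\,dt+\frac12\iint(V+4\lambda Q)\sigma_0\sigma_0}\Big\rangle\\
&-\mathbb E\log\big\langle e^{\int z'(\sigma(t))\,dt}\big\rangle-\lambda\int Q^2 .
\end{aligned}
$$

The Gaussian fields $z$ and $z'$ have covariances $\xi'(R)$ and $\vartheta(R)$. The Gibbs measure here has couplings modified by $O(1/N)$, which does not affect the preceding steps.

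Both logarithms are continuous functionals of the law of the overlap array. To see this, approximate the logarithm by polynomials and integrate out the Gaussian fields. The first converges to $\Psi(0,0)$ with $\Lambda=\xi'(Q)+4\lambda Q$. The second converges to $\frac12\int\vartheta(Q)-\frac12\int\vartheta\,d\mu_\theta$. The increments thus converge to $\mathcal F_Q(\Lambda,\mu_\theta)$, and so does their Cesàro mean $f_N$.

*Step 5. Positivity.* Let $q=\max\operatorname{supp}\mu_\theta$. Freeze $n$ further replicas $\sigma^l$ at time zero, and let $\bar\sigma$ be their mean. Choose a continuous $\psi\ge0$ that vanishes below $q-\varepsilon'$ and is positive at $q$. Put $w(\sigma)=\prod_l\psi(\sigma\cdot\sigma^l/N)$. Step 1, applied to $A=w(\sigma)(\sigma_i-\bar\sigma_i)$, gives

$$
\mathbb E\Big\langle w(\sigma(0))\,w(\sigma(\tau))\,\frac{(\sigma(0)-\bar\sigma)\cdot(\sigma(\tau)-\bar\sigma)}N\Big\rangle\ge0 .
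$$

In the limit the two weights coincide, and $\mathbb E\langle w^2\rangle\ge(\int\psi^2d\mu_\theta)^n>0$. Where $w\ne0$ we have $\sigma\cdot\bar\sigma/N\ge q-\varepsilon'$, while $|\bar\sigma|^2/N\le q+1/n$. Hence $Q(\tau)\ge q-2\varepsilon'-1/n$. Let $n\to\infty$ and $\varepsilon'\to0$. ∎

Now let $\theta\to0$. By compactness, each Parisi measure $\mu$ comes with a limiting kernel $Q\ge q:=\max\operatorname{supp}\mu$. The pair $(j^2Q,\mu)$ minimizes the unperturbed $\mathcal F_Q$, and the minimum is $f$.

We take first variations as in the classical theory [19]. Let

$$
dX_s=j^2\mu([0,s])\Psi'(s,X_s)\,ds+j\,dB_s,\qquad X_0=0,\qquad \gamma(s)=\mathbb E\Psi'(s,X_s)^2,
$$

where $B$ is Brownian motion. The linearized equation for $\Psi$ is the backward equation of $X$. In particular $\Psi'(s,X_s)$ is a martingale, and $\gamma'(s)=j^2\mathbb E\Psi''(s,X_s)^2$.

Varying $\mu$ shows that $s\mapsto\int_s^1(\gamma(r)-r)\,dr$ is minimal on the support of $\mu$. Since $\gamma(0)=0$ and $\gamma(1)<1$, this gives

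$$
\gamma(s)=s,\qquad j^2\mathbb E\Psi''(s,X_s)^2\le1\qquad(s\in\operatorname{supp}\mu). \tag{10}
$$

The second relation is the de Almeida–Thouless condition.

Put $D=Q-q\ge0$. Solving the equation for $\Psi$ on $[q,1]$ gives $\Psi(q,h)=\log(W+Z(j^2D,h))$. Varying $\Lambda$ and using (10) then gives

$$
D=\mathbb E D_{j^2D,X_q},\qquad j\int D=j\,\mathbb E\Psi''(q,X_q)\le1. \tag{11}
$$

### The phase boundary

**Proof of (c).** Suppose that $q_0=\min\operatorname{supp}\mu>0$. Then $X_{q_0}$ is Gaussian with variance $j^2q_0$. The function $\Psi'(q_0,\cdot)$ is odd, bounded and nonzero, so the Gaussian Poincaré inequality is strict for it. By (10),

$$
q_0=\mathbb E\Psi'^2<j^2q_0\,\mathbb E\Psi''^2\le q_0,
$$

a contradiction. Thus $0\in\operatorname{supp}\mu$ at every coupling.

If $q=0$, then (11) makes $Q$ a solution of (2) with $j\int Q\le1$. By (a) this is impossible for $j>j_c$. The variance bound follows by compactness. ∎

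**Proof of (b).** Let $j\le j_c$ and $F=\Psi'(q,\cdot)$. Lemma 4 and (11) give $0<F'\le\chi_*\le1/j$. Suppose that $q>0$.

If $q$ is an accumulation point of the support, (10) gives $\gamma'(q)=1$. This forces $F'\equiv1/j$, which is impossible because $F$ is bounded.

Otherwise let $q_1$ be the preceding support point, and put $v=j^2(q-q_1)$. Given $X_{q_1}=y$, the variable $X_q$ has density proportional to

$$
\exp\big\{\mu([0,q_1])\Psi(q,x)-(x-y)^2/2v\big\}.
$$

Its conditional mean of $F$ is $\Psi'(q_1,y)$. Differentiating in $y$ gives $\operatorname{Cov}(F(X_q),X_q\mid y)=v\Psi''(q_1,y)$.

As $F$ is strictly increasing, $1/j$-Lipschitz and bounded, its conditional variance is strictly less than $1/j$ times this covariance. By (10),

$$
q-q_1=\mathbb E\operatorname{Var}\big(F(X_q)\mid X_{q_1}\big)<\frac vj\,\mathbb E\Psi''(q_1,X_{q_1})\le q-q_1,
$$

again a contradiction. Therefore $\mu=\delta_0$. By (11) and (a) we have $Q=C$, and $f=\mathcal F_C(j^2C,\delta_0)$ is the stated expression.

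For the unperturbed overlap, use

$$
\partial_\lambda f_N=\mathbb E\langle\|R_{11}\|_2^2\rangle,\qquad
\partial_jf_N=\tfrac j2\,\mathbb E\langle\|R_{11}\|_2^2-R^2\rangle+O(1/N).
$$

At generic parameters these derivatives converge as $N\to\infty$. As the parameters approach $(j,0)$, the limits tend to $\int C^2$ and $\frac j2\int C^2$. Convexity in $\lambda$ and in $j$ then gives, at $\theta=0$,

$$
\limsup\partial_\lambda f_N\le\int C^2,\qquad\liminf\partial_jf_N\ge\tfrac j2\int C^2 .
$$

Hence $\mathbb E\langle R^2\rangle\to0$. ∎

**Proof of (d).** Any limit of the pairs $(Q,\mu)$ as $j\downarrow j_c$ is such a pair at $j_c$. By (b) it equals $(C_*,\delta_0)$.

The derivative of $\mathcal T$ at $K_*$ is symmetric and preserves positivity. By Lemma 3(i) its norm on $L^1$ is less than $j_c^{-2}$, and by symmetry the same holds on $L^\infty$ and $L^2$. Therefore $C$ continues analytically through $j_c$. Also, for $j$ near $j_c$,

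$$
P_j(\Lambda)=\log\big(W+Z(\Lambda,0)\big)-\frac1{4j^2}\int\Lambda^2
$$

is concave near $K_*$, with its maximum there at $j^2C$. For $j$ slightly above $j_c$,

$$
f\le\mathcal F_Q(j^2Q,\delta_0)=P_j(j^2Q)\le P_j(j^2C).
$$

Equality in the first step would make $(j^2Q,\delta_0)$ a minimizer, and (11) would then contradict (a). So $f$ equals the analytic function $P_j(j^2C)$ below $j_c$ and is strictly smaller just above it. ∎

**Proof of (e).** Let $j=j_c(U)$ and $j'=j\sqrt{p_*}$. Let $\bar c(j')$ be the minimal 2S solution at coupling $j'$. The kernel $C_*/p_*$ solves the 2S equation at $j'$, so it is at least $\bar c(j')$. Along the iteration that produces $C_*$ we have $p\le p_*$, so by induction $C_*\le p_*\bar c(j')$. Therefore

$$
1=j\,p_*\int\bar c(j').
$$

This says that $j'\int\bar c(j')=p_*^{-1/2}>1$, so $j'>j_c(\infty)$. It follows that $\int\bar c(j')\ge1/j_c(\infty)$, and hence $jp_*\le j_c(\infty)$.

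Finally, $1/p_*\le1+W/2\kappa$. This also gives $j_c\le(1+1/\kappa)/\chi_0=b\coth(b/2)$.

For the lower bound it now suffices to treat $U=\infty$. Let $\chi(x)=\int\mathcal T(xK_*)$ for $0\le x\le1$. Integrating (4) over the two points of $B$ gives

$$
\langle S^2;\sigma(0)\sigma(\tau)\rangle\le2\chi^2\big(1-c_0(\tau)\big).
$$

Thus $\chi'\le\chi^2\int K_*(1-c_0)$. Integrate in $x$, using $\chi(1)=1/j_c$, $\int K_*=j_c$ and $K_*\ge j_c^2c_0$. The result is

$$
2j_c-j_c^2\int c_0^2\ge1/\chi_0 .
$$

Since $\int c_0^2\ge\chi_0/2$, the number $z=j_c\chi_0$ satisfies $2z-z^2/2\ge1$. Hence $z\ge2-\sqrt2$. ∎

## 3 Discussion

The qualitative picture of [11] survives the removal of both approximations. The 4S model has a single continuous transition as the coupling grows, and its order parameter is not replica symmetric anywhere in the ordered phase. The same holds for every repulsion $U$. The 2S model enters as the limiting case in which all vacancy terms of Lemma 3 vanish.

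The two representations are inequivalent at every positive temperature. By (e), the relative distance between their boundaries has exactly the order of $1-p_*$, the vacancy density on the critical line. This density is exponentially small in $\beta\Gamma$, so the two boundaries have the same accumulation points at $T=0$.

These points lie in $J\le\Gamma\le(1+1/\sqrt2)J$. The static value $2J$ is therefore incorrect, while the estimates of [3] are consistent with the bounds. The paramagnetic region at all temperatures also extends from $\Gamma>4J$, obtained in [9] for ordinary spins, to $\Gamma\ge1.71J$ for both representations.

Some questions are not settled here. Part (c) uses the standard definition of the order parameter through a vanishing perturbation, and it does not count the levels of symmetry breaking. We have not proved that the critical temperature is monotone in $\Gamma$, or that the boundary has a single accumulation point at $T=0$. The conjecture of [11] on the block parameter at zero temperature is also outside our scope.

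To summarize, the boundary of the fermionic spin glass in a transverse field is given exactly by $j\int C=1$, with $C$ the minimal solution of the dynamical equation (2). The unphysical states shift this boundary, but they do not make the transition discontinuous or restore replica symmetry in the ordered phase.
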